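\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\rej}{\mathrm{rej}}
\newcommand{\dig}{\mathrm{dig}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Robust Communication Complexity of Hypergraph Matching:\\ Greedy Is Optimal up to a Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum matching in $k$-uniform hypergraphs whose edges are \emph{randomly} divided among many parties, or arrive in a \emph{random} order. Greedy finds a $1/k$-approximation in near-linear space, whatever the order. We ask how much better one can do when the order is random.

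For graphs, the gain is as large as possible. A line of work that includes the $2/3$-approximation of Bernstein [ICALP'20] and the two-party $5/6$-approximation of Azarmehr and Behnezhad [ICALP'23] recently led to a one-pass $(1-\varepsilon)$-approximation by Farhadi, Hajiaghayi, and Mahdavi [2026]. In adversarial order, $1/2$ is optimal.

We prove that for hypergraphs the gain is at most a constant factor. There is an absolute constant $K$ such that, for all fixed $c\ge1$ and $k\ge Kc$, a $(Kc/k)$-approximation in $r$ passes over a random-order stream requires $\Omega(n^c/r)$ bits. Hence the best ratio in the random-order semi-streaming model is $\Theta(1/k)$. This remains true with any fixed polynomial amount of space and number of passes. The bound is unconditional, applies to $k$-partite hypergraphs, and holds even for estimating the size of the matching.
\end{abstract}

\section{Introduction}

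A \emph{$k$-partite hypergraph} $G$ has $k$ parts of $n$ vertices each, and every edge has one vertex in each part. A \emph{matching} is a set of disjoint edges, and $\mu(G)$ is the size of a largest one. For $k=2$ this is bipartite matching. For larger $k$ it is $k$-dimensional matching, a special case of both $k$-set packing and the intersection of $k$ matroids. We study this problem in the \emph{robust communication} model of Chakrabarti, Cormode, and McGregor~\cite{CCM}, where each edge of a worst-case input goes to a random party, and in the closely related \emph{random-order streaming} model.

For graphs, these models are much easier than their adversarial versions. In one adversarial pass and $\widetilde O(n)$ space, Assadi, Jiang, and Xiang~\cite{AJX} showed that the greedy ratio of $1/2$ cannot be improved. In random order, Bernstein~\cite{Ber} obtained almost $2/3$ using edge-degree constrained subgraphs (EDCS), and Assadi and Behnezhad~\cite{AB} went slightly higher. Azarmehr and Behnezhad~\cite{AzB} proved that Bernstein's protocol gives almost $5/6$ for two parties, and almost $\frac23+\frac1{3P}$ for $P$ parties. Finally, Farhadi, Hajiaghayi, and Mahdavi~\cite{FHM} obtained a $(1-\varepsilon)$-approximation in one random-order pass.

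For hypergraphs, the known guarantees are of order $1/k$. These include greedy, its weighted variants~\cite{RFPUS}, the hypergraph version of EDCS~\cite{HS}, and local search~\cite{HuS}. NP-hardness~\cite{HSS,LST} does not explain this, since our models allow unlimited computation. Indeed, two parties can get $1/2$ for every $k$ by solving their own halves exactly. It is therefore natural to ask whether random order allows a $(1-\varepsilon)$-approximation for every fixed $k$, or at least a ratio that does not depend on $k$.

We show that it allows neither, and that greedy is within a constant factor of the best algorithm.

\begin{framed}
\begin{theorem}\label{thm:stream}
There is an absolute constant $K$ such that the following holds for all integers $c\ge1$ and $k\ge Kc$, and infinitely many $n$. Suppose that an algorithm makes $r$ passes over a random-order stream of a $k$-partite hypergraph $G$, and distinguishes $\mu(G)=n$ from $\mu(G)<\frac{Kc}{k}\cdot n$ with probability at least $2/3$. Then it uses $\Omega(n^c/r)$ bits of memory.
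\end{theorem}
\end{framed}

An algorithm that finds a $(Kc/k)$-approximate matching distinguishes the two cases. Taking $c=2$, the optimal random-order semi-streaming ratio is therefore $\Theta(1/k)$. Larger values of $c$ show that any fixed polynomial in space and passes buys only a constant factor. Taking $c=\lfloor k/(2K)\rfloor$ for large $k$ shows that a $1/2$-approximation needs $n^{\Omega(k)}/r$ bits, whereas the entire input fits in $n^k$ bits. The same bounds hold for the intersection of $k$ partition matroids.

The closest earlier lower bound that we know is due to Feldman, Norouzi-Fard, Svensson, and Zenklusen~\cite{FNSZ}. For $k$ matroid constraints and one \emph{adversarial} pass, they show that memory superpolynomial in $k$ is needed to beat a ratio of order $(\log k)/k$. Theorem~\ref{thm:stream} has no logarithmic loss, gives a polynomial bound in $n$ for fixed $k$, and allows both random order and many passes. We are not aware of earlier work that rules out even a $(1-\varepsilon)$-approximation in the random-order semi-streaming model for some fixed $k$ and $\varepsilon$.

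We derive Theorem~\ref{thm:stream} from a bound in the robust communication model, which holds even with unlimited interaction.

\begin{framed}
\begin{theorem}\label{thm:comm}
For $K,c,k,n$ as in Theorem~\ref{thm:stream}, any $n^3$-party protocol in the robust communication model that distinguishes $\mu(G)=n$ from $\mu(G)<\frac{Kc}{k}\cdot n$ with probability at least $2/3$ communicates $\Omega(n^{c+3})$ bits in total. In particular, a one-way protocol needs a message of $\Omega(n^c)$ bits.
\end{theorem}
\end{framed}

The number of parties in such a statement has to grow at least with $k$, because one of $P$ parties holds a $1/P$-approximation by itself. We also note that our constant $K$ is large. The theorems do not determine the best ratio for small values such as $k=3$.

\section{Technical Overview}

We hide a perfect matching among edges that individually look just like its own. Take a huge family of perfect matchings on the same vertices. A \emph{noise edge} is a random edge of a random member of the family. The input consists of polynomially many noise edges, and possibly one entire member. Detecting that member is as hard as multi-party set disjointness. This outer argument follows lower bounds for frequency moments~\cite{AMOP} and maximum coverage~\cite{MV}.

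The main task is to build a family whose members \emph{cannot be mixed}: the noise must have no matching larger than $O(n/k)$. The noise has a nearly perfect fractional matching, so the obstruction must come from integrality. If $k$ may grow logarithmically with the number of noise edges, random edges provide one. For fixed $k$ they do not, since many random matchings mix very well. Families based on Behrend's construction~\cite{Beh} are known to prevent \emph{perfect} mixtures~\cite{DM,PSZ}. We need to prevent mixtures of density $O(1/k)$, and we do so in three steps.

First, we identify the members of the family with the codewords of a locally testable code. An edge asserts a few bits of its codeword. The code has an \emph{isolation} property: eight suitably chosen bits agree with no other codeword. To obtain it, we combine Behrend's sphere with long-code tables~\cite{BGS} and a PCP of proximity. If all the edges of a matching had to agree with one codeword, the matching could then contain almost no noise.

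Second, we turn disagreements into intersections. Ports that make assertions about the same variables are grouped at random into affine planes. A port occupies the line whose slope is its asserted value, so equal values give disjoint lines and different values give crossing lines. Affine planes and random degree reduction also drive the NP-hardness result of Lee, Svensson, and Thiery~\cite{LST}. With planes of order $R$ and a constant number of ports per edge, we have $k=O(R)$. We show that a matching of density $\Omega(1/R)$ is within divergence $O(\log R)$ of an experiment in which the ports choose their values independently.

Third, we decode such a matching. To avoid losing a factor of $\log k$, each port has to assert $\Theta(\log R)$ bits at once. We then face a direct product test with exponentially small acceptance probability, as in~\cite{IKW,DS}. We give a short entropy analysis of the version we need, in the spirit of parallel repetition~\cite{Raz}. Each tested variable is shuffled together with an \emph{anchor} and a \emph{decoy}. Since a port cannot tell anchors from decoys, agreement on the anchors makes the values of the decoys predictable. Since it cannot tell decoys from tested variables either, the same predictor works for those.

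The decoded codeword is not global, as it depends on the anchors and decoys. This is enough for us. The parts of an edge share their anchors and decoys, so isolation still applies. Moreover, there are only $e^{o(n)}$ possible decoders, and random noise defeats all of them.

\section{Preliminaries}

We begin with the two models.

\begin{definition}
In the $P$-party robust communication model, every edge goes to an independent uniformly random party. The parties share random coins and write messages on a common blackboard. The cost of a protocol is the maximum total number of bits written.

In the random-order streaming model, the edges are permuted uniformly at random, and every pass reads them in this same order. In both models, the success probability is over the partition or order as well as the coins, and computation is unrestricted.
\end{definition}

Inputs have no repeated edges. Asymptotic notation treats $k$ and $c$ as fixed.

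\subsection*{Background on Complexity}

The first proposition is the standard Boolean form of a PCP of proximity, also called an assignment tester.

\begin{proposition}[\cite{Din}; see also \cite{BGHSV}]\label{prp:pcp}
There are constants $q\ge1$ and $\eta\in(0,1]$ with the following property. For every satisfiable Boolean circuit of size $s$ with input variables $V_0$, there are a set $V\supseteq V_0$ of Boolean variables and a list of $s^{O(1)}$ constraints, each on $q$ variables, such that:
\begin{itemize}
\item every accepted input extends to an assignment that satisfies all the constraints;
\item if $z\in\{0,1\}^V$ violates an $\varepsilon$ fraction of the constraints, then $z$ differs from some accepted input on at most an $\varepsilon/\eta$ fraction of $V_0$.
\end{itemize}
\end{proposition}

\begin{proposition}[\cite{Gro,Jay}]\label{prp:disj}
Suppose that $n$ players hold sets $S_1,\dots,S_n\subseteq[u]$. The sets are either pairwise disjoint, or have one common element and are otherwise pairwise disjoint. Any randomized blackboard protocol that decides which is the case, with error at most $0.4$, communicates $\Omega(u/n)$ bits.
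\end{proposition}

\subsection*{Divergence Inequalities}

We measure entropy and Kullback--Leibler divergence in nats. Given a law $\cP$ and a reference law $\cR$, we write $\KL(X)=\KL(\cP(X)\,\|\,\cR(X))$ and
\[
\KL(Y\mid X;a)=\E_{(X,a)\sim\cP}\ \KL\big(\cP(Y\mid X,a)\,\big\|\,\cR(Y\mid X)\big).
\]
Note that only $\cP$ is conditioned on the variable $a$ after the semicolon. We omit $a$ when there is none.

\begin{proposition}[see \cite{CT}]\label{prp:kl}
The following hold.
\begin{enumerate}
\item $\KL(Y_1,Y_2\mid X;a)=\KL(Y_1\mid X;a)+\KL(Y_2\mid X,Y_1;a)$. Applying a function to $Y$, or to $(X,Y)$, does not increase $\KL(Y\mid X;a)$.
\item If $Y_1,\dots,Y_s$ are independent given $X$ under $\cR$, then $\sum_i\KL(Y_i\mid X;a)\le\KL(Y_1,\dots,Y_s\mid X;a)$.
\item $\KL(Y\mid X)\le\KL(Y\mid X;a)\le\KL(Y\mid X)+H(a)$.
\item (Pinsker) The total variation distance of $\cP$ and $\cR$ is at most $\sqrt{\KL(\cP\|\cR)/2}$.
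\item (Donsker--Varadhan) For every $f\ge0$, we have $\E_\cP\ln f\le\KL(\cP\|\cR)+\ln\E_\cR f$.
\end{enumerate}
\end{proposition}

\section{Perfect Matchings That Cannot Be Mixed}

In this section we prove the following lemma, from which both theorems will follow.

\begin{lemma}\label{lem:gadget}
There are absolute constants $p,m_0\ge1$ and $\delta\in(0,1]$ with the following property. Let $m\ge m_0$ be even, and put
\[
R=8^m,\qquad \alpha=p/R,\qquad k_0=8(1+pR).
\]
For infinitely many multiples $n$ of $R$, there is a $k_0$-partite hypergraph with parts of size $n$ and distinct edges $e(J,\sigma)$, where $J\in\cJ$, $\sigma\in[n]$, and $|\cJ|\ge n^\delta$. There is also a set $\cD$ of $e^{o(n)}$ \emph{decoders}. Each decoder $\Gamma$ assigns to each $\sigma$ a list $\Gamma(\sigma)\subseteq\cJ$ of size at most $n^{-\delta}|\cJ|$. They satisfy:
\begin{enumerate}
\item[(a)] For every $J$, the edges $e(J,\sigma)$ with $\sigma\in[n]$ form a perfect matching.
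\item[(b)] For every matching of $\alpha n$ edges, there is a decoder $\Gamma$ such that at least $9/10$ of its edges $e(J,\sigma)$ have $J\in\Gamma(\sigma)$.
\end{enumerate}
\end{lemma}

We first construct the code and then the hypergraph. After that, we fix the wiring of the hypergraph and prove~(b).

\subsection*{A Code with Isolating Probes}

A \emph{test} $\omega$ on a set $V$ of Boolean variables is a $Q$-tuple of variables together with a predicate on their values. One of these variables, $x(\omega)$, is called the \emph{probe} of the test. Given an indexed family $\Omega$ of tests, let $\rej(z)$ be the fraction of them that an assignment $z$ fails.

\begin{lemma}\label{lem:code}
There are absolute constants $Q$ and $\eta\in(0,1]$ such that, for infinitely many $t$, there are a set $V$, codewords $z^1,\dots,z^t\in\{0,1\}^V$, and a family $\Omega$ of tests with $t\le|\Omega|\le t^{O(1)}$, satisfying the following.
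\begin{enumerate}
\item[(i)] The $Q$ variables of a uniformly random test all have the same marginal distribution $\pi$.
\item[(ii)] Every codeword passes every test. For every $z\in\{0,1\}^V$, there is a $j$ such that
\[
\Pr_{\omega\in\Omega}\big[z(x(\omega))\ne z^j(x(\omega))\big]\le\rej(z)/\eta.
\]
\item[(iii)] For every $j\in[t]$ and $b\in\{0,1\}^3$, there is a permutation $\phi^j_b$ of $\Omega$. The map $\phi^j_{000}$ is the identity, and $j\mapsto\phi^j_{100}(\omega)$ is injective for every $\omega$.
\item[(iv)] For every $\omega$, if $z^{j'}$ agrees with $z^j$ on the probes of all eight tests $\phi^j_b(\omega)$, then $j'=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a large integer $s$ and put $d=s^2$. Every vector in $\{0,\dots,s-1\}^d$ has squared length less than $d^2$. Hence some $t\ge s^d/d^2$ of these vectors, $v_1,\dots,v_t$, have the same length. For $y\in\Z_{d^2}$, let $\dig_0(y),\dig_1(y)\in\Z_d$ be its two digits in base $d$.

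The \emph{data variables} are the triples $(X,Z,\ell)$, where $X\in\Z_{d^2}^d$, $Z:\Z_d\to\{0,1\}$, and $\ell\in\{0,1\}$. Call this set $V_0$. We have $|V_0|=2^{d+1}s^{4d}$, so $t\le|V_0|\le t^5$ for large $s$. Define
\[
z^j(X,Z,\ell)=Z\big(\dig_\ell(\ip{X}{v_j})\big).
\]
A circuit of size $t^{O(1)}$ accepts exactly these $t$ strings. Apply Proposition~\ref{prp:pcp} to it, and extend each $z^j$ to a satisfying assignment on $V$.

Let $Q=q+1$. A test is specified by a constraint, a data variable that serves as the probe, and a shift in $\Z_Q$. Its tuple lists the $q$ variables of the constraint and the probe, rotated cyclically by the shift. Its predicate is the constraint. The shift gives (i), and Proposition~\ref{prp:pcp} gives (ii).

For $b=(b_1,b_2,b_3)$, the map $\phi^j_b$ changes only the probe. It replaces $(X,Z,\ell)$ by $(X',Z',\ell')$, where $X'=X+b_1v_j$ and $\ell'=\ell\oplus b_2$. If $b_3=0$ then $Z'=Z$. If $b_3=1$ then $Z'$ is $Z$ with its value at $\dig_{\ell'}(\ip{X'}{v_j})$ flipped. This map is invertible, and (iii) follows.

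For (iv), fix $b_1$ and $b_2$. The codeword $z^j$ takes different values on the two probes with $b_3=0$ and $b_3=1$. So does $z^{j'}$, which means that it reads the flipped entry of $Z$. Thus $\dig_{\ell'}(\ip{X'}{v_{j'}})=\dig_{\ell'}(\ip{X'}{v_j})$. Letting $b_2$ and $b_1$ vary, we get
\[
\ip{X}{v_{j'}}\equiv\ip{X}{v_j}\quad\text{and}\quad\ip{X+v_j}{v_{j'}}\equiv\ip{X+v_j}{v_j}\pmod{d^2}.
\]
Subtracting gives $\ip{v_j}{v_{j'}}\equiv\|v_j\|^2$. Both sides lie in $[0,d^2)$, so they are equal as integers. Since the two vectors have the same length, $v_{j'}=v_j$.
\end{proof}

\subsection*{The Hypergraph}

Fix an integer $C\ge7$ such that $\gamma=7/C$ satisfies
\begin{equation}\label{eq:gamma}
208\,Q\sqrt\gamma/\eta\le1/20.
\end{equation}
Let $p=QC^2$, and let $m_0$ be an even integer with $\ln(8^{m_0})\ge p+2$. Fix an even $m\ge m_0$, and take the code of Lemma~\ref{lem:code} with $t$ tending to infinity. We identify $(\{0,1\}^3)^m$ with the field $\F_R$ in an arbitrary way. The construction is as follows.

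\begin{framed}
\noindent\textbf{Slots.} A slot $\sigma$ consists of a copy number in $[Rt]$ and a \emph{description}. The description has $C$ \emph{blocks} $g\in[C]$, each with $C$ \emph{groups} $h\in[C]$. It specifies:
\begin{itemize}
\item for each block $g$, a list of $m$ tests, whose first variables form the \emph{anchor} $T_g\in V^m$;
\item for each group $(g,h)$, a list of $m$ tests, whose first variables form the \emph{decoy} $D_{g,h}\in V^m$;
\item for each group $(g,h)$, another list of tests $\omega_{g,h}\in\Omega^m$;
\item for each group $(g,h)$ and each $\rho\in[Q]$, an \emph{arrangement} $A_{g,h,\rho}\in S_3^m$, where $S_3$ is the set of permutations of three objects.
\end{itemize}
All combinations occur. We let $n$ be the number of slots, and identify the slots with $[n]$.

\medskip\noindent\textbf{Gates and ports.} A \emph{gate} is a pair $(b,\sigma)$ with $b\in\{0,1\}^3$. It has $p$ \emph{ports}, one for each $(g,h,\rho)$. The \emph{type} of this port is $(b,g,h,\rho)$. Let $U_i$ be the $\rho$-th variable of the test $\omega_{g,h,i}$. The \emph{word} of the port is the element of $(V^3)^m$ whose $i$-th entry is the triple
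\[
(T_{g,i},\ D_{g,h,i},\ U_i),\quad\text{permuted by }A_{g,h,\rho,i}.
\]

\noindent\textbf{Wiring.} Ports with the same type and word form a \emph{class}. The size $N$ of a class is a multiple of $R$. Create $N/R$ \emph{planes} for the class, each a fresh copy of $\F_R^2$. A \emph{wiring} gives, for every class, a bijection from its ports to the pairs consisting of one of its planes and an intercept $\beta\in\F_R$. When a port takes the \emph{value} $F\in\F_R$, it occupies the line $\{(y,Fy+\beta):y\in\F_R\}$ of its plane.

\medskip\noindent\textbf{Edges.} The vertices are the gates and the points of the planes. Let $\cJ=[t]^{C\times m}$. Given $J\in\cJ$ and a slot $\sigma$, obtain the slot $\sigma_b$ by applying $\phi_b^{J_{g,i}}$ to $\omega_{g,h,i}$ for all $g,h,i$, and leaving everything else unchanged. The edge $e(J,\sigma)$ consists of the eight gates $(b,\sigma_b)$ and one line for each of their ports. The value of a port in block $g$ is obtained by evaluating $z^{J_{g,i}}$ on the three variables in the $i$-th entry of its word, for every $i$.
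\end{framed}

The number of slots is $n=Rt\cdot|\Omega|^{m(C+2C^2)}\cdot6^{mp}$. Thus, for an absolute constant $B\ge1$ and all large $t$,
\begin{equation}\label{eq:size}
t\,|\Omega|^{3m}\le n\le t^{Bm}.
\end{equation}
We put $\delta=1/(3B)$, so that $|\cJ|\ge n^\delta$.

\begin{claim}\label{cl:complete}
For every wiring, the hypergraph is $k_0$-partite with parts of size $n$, its edges are distinct, and property~(a) holds.
\end{claim}

\begin{proof}
For each $b$, the gates $(b,\sigma)$ form one part. For each type and each $y\in\F_R$, the points with first coordinate $y$ in the $n/R$ planes of that type form one part. This gives $8+8pR$ parts of size $n$, and every edge meets each of them once. By Lemma~\ref{lem:code}(iii), the gates of $e(J,\sigma)$ with $b=000$ and $b=100$ determine $\sigma$ and $J$. So the edges are distinct.

Now fix $J$. Each map $\sigma\mapsto\sigma_b$ is a bijection, so every gate and every port is used exactly once. The value of a port depends only on $J$ and on its class. Hence the ports in one plane have equal slopes and distinct intercepts, and their lines are disjoint.
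\end{proof}

\subsection*{Choosing the Wiring}

A \emph{label} of a gate gives a value to each of its ports. A set of distinct labeled gates is \emph{consistent} if any two of its ports in the same plane have the same value. Lines with different slopes meet, so the gates used by a matching are consistent.

The \emph{profile} of a labeled gate $(b,\sigma)$ consists of $b$, the description of $\sigma$, and the label. A \emph{rule} $\lambda$ assigns a distribution over values to every class. It defines a law $\cR_\lambda$ on profiles: choose $b$ and the description uniformly, and then draw the value of each port independently from the distribution of its class.

\begin{lemma}\label{lem:wiring}
For large $t$, there is a wiring with the following property. For every consistent set of $8\alpha n$ labeled gates, the law $\cP$ of the profile of a uniformly random member satisfies $\KL(\cP\|\cR_\lambda)\le3\ln R$ for some rule $\lambda$.
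\end{lemma}

\begin{proof}
Choose the bijections of the wiring uniformly and independently. Put $w=8\alpha n=8pn/R$, which is also the total number of planes. Every consistent set is induced by an assignment $\chi$ of a value to each plane. There are $R^w$ such assignments. For a given $\chi$, let $\lambda$ assign to each class the distribution of $\chi$ on a uniformly random plane of that class.

Fix $\chi$. Consider $u$ distinct ports in a class of size $N$. The probability that they receive prescribed values $F_1,\dots,F_u$ from their planes is at most
\[
\frac{\prod_{i=1}^u N\lambda(F_i)}{N(N-1)\cdots(N-u+1)}\le e^u\prod_{i=1}^u\lambda(F_i),
\]
since the denominator is at least $(N/e)^u$. Different classes are independent.

Also fix a law $\cP$ for which all the numbers $u_\xi=w\cP(\xi)$ are integers, where $\xi$ ranges over profiles. We bound the probability that $\chi$ induces a set of $w$ labeled gates with these counts. There are $Rt$ gates with a given $b$ and description. So the gates can be chosen in at most $\prod_\xi(Rt)^{u_\xi}/u_\xi!\le\prod_\xi(eRt/u_\xi)^{u_\xi}$ ways, where the products are over $\xi$ with $u_\xi>0$. The number of pairs consisting of $b$ and a description is $8n/(Rt)$. Hence the product of $\lambda$ over the ports of a profile $\xi$ equals $\cR_\lambda(\xi)\cdot8n/(Rt)$. The chosen gates have $pw$ ports in total, so the probability is at most
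\[
e^{pw}\prod_\xi\left(\frac{e\cdot8n\,\cR_\lambda(\xi)}{w\,\cP(\xi)}\right)^{u_\xi}
=\exp\Big(w\big(p+1+\ln(1/\alpha)-\KL(\cP\|\cR_\lambda)\big)\Big).
\]

There are $8nR^p/(Rt)$ profiles, and $\ln n=O(\ln t)$. Thus there are at most $(w+1)^{8nR^p/(Rt)}=e^{o(w)}$ choices of $\cP$. Take a union bound over all pairs $(\chi,\cP)$ with $\KL(\cP\|\cR_\lambda)>3\ln R$. Since $1/\alpha\le R$ and $\ln R\ge p+2$, the total probability is at most
\[
\exp\big(w(p+1-\ln R+o(1))\big)<1.\qedhere
\]
\end{proof}

\subsection*{Decoding a Large Matching}

Fix the wiring of Lemma~\ref{lem:wiring} and a matching with $\alpha n$ edges. Pick one of its edges $e(J,\sigma)$ and a string $b\in\{0,1\}^3$, uniformly and independently. Let $\cP$ be the law of this experiment. The gate $(b,\sigma_b)$ is a uniformly random member of a consistent set of $8\alpha n$ labeled gates. Its profile therefore has divergence at most $3\ln R\le7m$ from some $\cR=\cR_\lambda$.

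From now on, we keep the anchors and decoys but forget the tests that generated them. This does not increase the divergence. Under $\cR$, the anchors and decoys are independent samples from $\pi^m$.

Under $\cP$, all the ports of block $g$ give the same values to the anchor, namely
\[
a_g=\big(z^{J_{g,i}}(T_{g,i})\big)_{i\in[m]}\in\{0,1\}^m.
\]
The triple $(T_g,a_g,D_{g,h})$ is the same for all eight gates of an edge. Let $Y_{g,h}$ consist of the decoy, the tests, the arrangements, and the port values of group $(g,h)$ in the chosen gate. We first find a group on which the divergence is small.

\begin{claim}\label{cl:local}
There is a group $(g,h)$ with $\KL(T_g)\le\gamma m$ and $\KL(b,Y_{g,h}\mid T_g;a_g)\le\gamma m$.
\end{claim}

\begin{proof}
Under $\cR$, the blocks are independent given $b$. By Proposition~\ref{prp:kl}(2), some block $g$ has
\[
\KL(T_g,Y_{g,1},\dots,Y_{g,C}\mid b)\le7m/C=\gamma m.
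\]
The string $b$ is uniform under both laws, so $\KL(T_g)\le\gamma m$. By Proposition~\ref{prp:kl}(1) and (3),
\[
\KL(Y_{g,1},\dots,Y_{g,C}\mid b,T_g;a_g)\le\gamma m+m\ln2\le2m.
\]
Under $\cR$, the groups of this block are independent given $(b,T_g)$. So some $h$ has $\KL(Y_{g,h}\mid b,T_g;a_g)\le2m/C\le\gamma m$. Finally, $b$ is uniform and independent of $(T_g,a_g)$ under $\cP$, so $\KL(b\mid T_g;a_g)=0$. The chain rule completes the proof.
\end{proof}

Fix this group and drop the subscripts $g,h$. In particular, $J_i$ means $J_{g,i}$, and $\omega\in\Omega^m$ is the list of tests in the chosen gate. We call $\kappa=(T,a,D)$ the \emph{context}.

Under both laws, also draw an independent uniform $\rho\in[Q]$, and consider port $\rho$ of the group. Let $U\in V^m$ be its tested variables, $A$ its arrangement, $W$ its word, and $F$ its value. Put $O=(b,\rho,D,U,A,F)$. Claim~\ref{cl:local} gives
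\begin{equation}\label{eq:port}
\KL(O\mid T;a)\le\gamma m.
\end{equation}
Under $\cR$, the variables $b,\rho,T,D,U,A$ are independent. By Lemma~\ref{lem:code}(i), each of $T,D,U$ has law $\pi^m$. Given all of these, the law of $F$ depends only on $(b,\rho,W)$. We write $F[T_i]$, $F[D_i]$, and $F[U_i]$ for the bits of $F$ at the places where $A_i$ puts the anchor, the decoy, and the tested variable.

The next claim shows that the values of the decoys are predictable.

\begin{claim}\label{cl:decoy}
For every $S\subseteq[m]$, there are Boolean functions $\psi_{S,i}$, for $i\in S$, such that
\[
\sum_{i\in S}\Pr_\cP\big[F[D_i]\ne\psi_{S,i}(T,a,D_{S\setminus\{i\}},D_i)\big]\le5\gamma m.
\]
\end{claim}

\begin{proof}
Draw $(T,a,D_S)$ from $\cP$, and then draw $O$ and $O'$ independently from $\cP$ conditioned on it. Let $\cP^*$ be the law of $(T,O,O')$. Define $\cR^*$ by drawing $(T,D_S)$ from $\cR$, and then drawing $O$ and $O'$ independently from $\cR$ conditioned on it. By Proposition~\ref{prp:kl}(1) and (3), Claim~\ref{cl:local}, and \eqref{eq:port},
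\[
\KL(\cP^*\|\cR^*)\le\KL(T)+\KL(D_S\mid T;a)+2\,\KL(O\mid T,D_S;a)\le3\gamma m.
\]

For $i\in S$, let $x_i$ indicate that $F[T_i]\ne F'[T_i]$, and let $y_i$ indicate that $F[D_i]\ne F'[D_i]$. Define
\[
f=\prod_{i\in S}(1-x_i)\,2^{y_i}.
\]
Consider the operation that swaps $T_i$ with $D_i$, and changes $A_i$ and $A'_i$ so that both words stay the same. It leaves $F$ and $F'$ untouched. This operation preserves $\cR^*$, exchanges $x_i$ with $y_i$, and does not affect the other factors of $f$. The average of $(1-x_i)2^{y_i}$ and $(1-y_i)2^{x_i}$ is at most $1$ for all bits $x_i,y_i$. Averaging over the swaps at all $i\in S$ gives $\E_{\cR^*}f\le1$.

Under $\cP^*$, both ports give the values $a$ to the anchor, so every $x_i$ is zero. Proposition~\ref{prp:kl}(5) now gives
\[
\ln2\cdot\sum_{i\in S}\E_{\cP^*}y_i=\E_{\cP^*}\ln f\le3\gamma m.
\]
Let $\psi_{S,i}$ be the more likely value of $F[D_i]$ given $(T,a,D_S)$, defined arbitrarily on arguments of probability zero. The probability that a bit differs from its more likely value is at most the probability that two independent copies of it differ. So $\psi_{S,i}$ errs with probability at most $\E_{\cP^*}y_i$. The claim follows because $3/\ln2<5$.
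\end{proof}

We now transfer these predictors to the tested variables. The resulting assignments depend only on the context and on $i$. In particular, they do not depend on $b$ or $\rho$.

\begin{claim}\label{cl:predict}
There are assignments $z_{\kappa,i}\in\{0,1\}^V$ such that, for an independent uniform $i\in[m]$,
\[
\Pr_\cP\big[F[U_i]\ne z_{\kappa,i}(U_i)\big]\le12\sqrt\gamma.
\]
\end{claim}

\begin{proof}
Encode $A_i$ by the place $\tau_i$ of the anchor, and a bit $\theta_i$ that says which of the other two places holds the decoy. Let $X=(b,\rho,W,F,\tau)$. This determines $T$ and $a$. Under $\cR$, the vector $\theta$ is uniform given $X$. So \eqref{eq:port} and the chain rule give $\KL(\theta\mid X)\le\gamma m$.

Choose a uniformly random ordering of $[m]$ and an independent uniform $\ell\in\{m/2+1,\dots,m\}$. Let $S$ consist of the first $\ell$ elements of the ordering, and let $i$ be the last of them. Then $i$ is uniform in $[m]$, and it is uniform in $S$ given $S$. By Claim~\ref{cl:decoy},
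\begin{equation}\label{eq:decoy}
\Pr\big[F[D_i]\ne\psi_{S,i}(T,a,D_{S\setminus\{i\}},D_i)\big]\le10\gamma.
\end{equation}
Applying the chain rule along each fixed ordering gives
\[
\E_{S,i}\ \KL(\theta_i\mid X,\theta_{S\setminus\{i\}})\le2\gamma.
\]

Condition on $S$, $i$, $X$, and $\theta_{S\setminus\{i\}}$. This fixes the function $\psi_{S,i}(T,a,D_{S\setminus\{i\}},\cdot)$. It also fixes the two non-anchor variables in the $i$-th entry of the word, together with their values. Only $\theta_i$ remains unknown, and it decides which of the two is $D_i$ and which is $U_i$. So the conditional error probabilities of this function on $D_i$ and on $U_i$ differ by at most $|\Pr[\theta_i=0]-\Pr[\theta_i=1]|$. By Pinsker's and Jensen's inequalities, the expectation of this quantity is at most $\sqrt{2\cdot2\gamma}=2\sqrt\gamma$. Combining this with \eqref{eq:decoy},
\[
\Pr\big[F[U_i]\ne\psi_{S,i}(T,a,D_{S\setminus\{i\}},U_i)\big]\le10\gamma+2\sqrt\gamma\le12\sqrt\gamma.
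\]
For each $i$, fix the set $S\ni i$ that minimizes this error, and put $z_{\kappa,i}(v)=\psi_{S,i}(T,a,D_{S\setminus\{i\}},v)$.
\end{proof}

Let $j(\kappa,i)$ be the index that Lemma~\ref{lem:code}(ii) provides for $z_{\kappa,i}$. It identifies the codeword of a typical edge of the matching.

\begin{claim}\label{cl:identify}
For a uniformly random edge of the matching and an independent uniform $i\in[m]$, we have $\Pr[j(\kappa,i)\ne J_i]\le1/20$.
\end{claim}

\begin{proof}
By construction, $F[U_i]=z^{J_i}(U_i)$. Apply Claim~\ref{cl:predict} and a union bound over $\rho$. Except with probability $12Q\sqrt\gamma$ over the edge, $b$, and $i$, the assignment $z_{\kappa,i}$ agrees with $z^{J_i}$ on all the variables of $\omega_i$. When this happens, it passes that test.

Under $\cR$, the tests $\omega_1,\dots,\omega_m$ are uniform and independent given $(T,D)$. Claim~\ref{cl:local} therefore gives $\sum_i\KL(\omega_i\mid T,D;a)\le\gamma m$. By Pinsker's inequality, the law of $\omega_i$ given $\kappa$ is within total variation distance $\sqrt\gamma$ of uniform, on average over $\kappa$ and $i$. It follows that
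\[
\E\,\rej(z_{\kappa,i})\le12Q\sqrt\gamma+\sqrt\gamma\le13Q\sqrt\gamma.
\]
By Lemma~\ref{lem:code}(ii) and the same total variation bound, $z_{\kappa,i}$ and $z^{j(\kappa,i)}$ differ on the probe $x(\omega_i)$ with probability at most $13Q\sqrt\gamma/\eta+\sqrt\gamma$. Altogether,
\[
\Pr\big[z^{j(\kappa,i)}(x(\omega_i))\ne z^{J_i}(x(\omega_i))\big]\le\frac{13Q\sqrt\gamma}{\eta}+\sqrt\gamma+12Q\sqrt\gamma\le\frac{26Q\sqrt\gamma}{\eta}.
\]

Now fix the edge and $i$. As $b$ varies, $\kappa$ stays the same, while $\omega_i$ runs over the eight images of one test under the maps $\phi_b^{J_i}$. If $j(\kappa,i)\ne J_i$, then Lemma~\ref{lem:code}(iv) shows that the event above occurs for at least one $b$. Thus $\Pr[j(\kappa,i)\ne J_i]\le8\cdot26Q\sqrt\gamma/\eta$, which is at most $1/20$ by \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
By Claim~\ref{cl:complete}, it remains to define the decoders and check (b). A decoder $\Gamma$ is specified by a group $(g,h)$ and a function $j(\kappa,i)\in[t]$ of a context and an index $i\in[m]$. There are at most $2^m|\Omega|^{2m}$ contexts. By \eqref{eq:size},
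\[
\ln|\cD|\le2\ln C+m2^m|\Omega|^{2m}\ln t=o(n).
\]
Let $T$ and $D$ be the anchor and decoy of group $(g,h)$ in a slot $\sigma$. The list $\Gamma(\sigma)$ contains every $J$ for which there is an $a\in\{0,1\}^m$ with $J_{g,i}=j((T,a,D),i)$ for at least $m/2$ values of $i$. For large $t$,
\[
|\Gamma(\sigma)|/|\cJ|\le2^m\cdot2^m\cdot t^{-m/2}\le t^{-m/3}\le n^{-\delta}.
\]
Given a matching with $\alpha n$ edges, take the group from Claim~\ref{cl:local} and the function from Claim~\ref{cl:identify}. By Markov's inequality, at most $1/10$ of its edges have $j(\kappa,i)\ne J_i$ for more than half of the indices $i$. Every other edge $e(J,\sigma)$ has $J\in\Gamma(\sigma)$.
\end{proof}

\section{From the Construction to the Lower Bounds}

We now combine several copies of Lemma~\ref{lem:gadget}, so that the lists become too sparse for the noise to hit. Put
\[
L=\lceil2(c+8)/\delta\rceil\le19c/\delta,
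\]
and let $m$ be the largest even integer with $16pL\cdot8^m\le k$. If the absolute constant $K$ is large enough and $k\ge Kc$, then $m\ge m_0$. By the choice of $m$, we also have $Lk_0\le k$ and
\begin{equation}\label{eq:alpha}
\alpha=\frac{p}{8^m}<\frac{1024\,p^2L}{k}\le\frac{Kc}{k}.
\end{equation}

Take $L$ vertex-disjoint copies of the hypergraph of Lemma~\ref{lem:gadget}, and $k-Lk_0$ further parts, each a copy of $[n]$. For $\mathbf J=(J^1,\dots,J^L)\in\cJ^L$ and $\sigma\in[n]$, let the edge $e(\mathbf J,\sigma)$ consist of $e(J^y,\sigma)$ in copy $y$ for every $y\in[L]$, and the vertex $\sigma$ in each further part. These edges are distinct, and for each $\mathbf J$ they form a perfect matching.

A \emph{noise edge} is $e(\mathbf J,\sigma)$ for uniformly random $\mathbf J$ and $\sigma$. Put $u=n^{c+4}$ and $M=2un^3=2n^{c+7}$. We use two input distributions.

\begin{framed}
\noindent\textbf{No:} The input consists of $M$ independent noise edges.

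\smallskip\noindent\textbf{Yes:} The input consists of the $n$ edges $e(\mathbf J,\sigma)$, $\sigma\in[n]$, for one uniformly random $\mathbf J$, together with $M-n$ independent noise edges.
\end{framed}

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, the $M$ edges are distinct under either distribution. A Yes input has $\mu(G)=n$. With probability $1-o(1)$, a No input has $\mu(G)<\alpha n$.
\end{lemma}

\begin{proof}
We have $|\cJ|^L\ge n^{2c+16}$. So a repeated edge occurs with probability at most $M^2/|\cJ|^L=o(1)$. A Yes input contains a perfect matching by construction.

For a No input, fix decoders $\Gamma_1,\dots,\Gamma_L$. Call $e(\mathbf J,\sigma)$ \emph{explained} if $J^y\in\Gamma_y(\sigma)$ for at least $L/2$ values of $y$. For large $n$, a noise edge is explained with probability at most
\[
2^Ln^{-\delta L/2}\le2^Ln^{-c-8}\le1/M.
\]
Let $w=\lceil\alpha n/2\rceil$. The probability that at least $w$ of the input edges are explained is at most $\binom Mw M^{-w}\le1/w!$. There are $e^{o(n)}$ choices of the decoders. So with probability $1-o(1)$, no choice explains $w$ input edges.

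Suppose that the input has a matching of $\alpha n$ edges. It induces a matching of the same size in each copy $y$. Choose $\Gamma_y$ for that matching by Lemma~\ref{lem:gadget}(b). On average, an edge of the matching misses its list in at most $L/10$ copies. By Markov's inequality, at least $4/5$ of its edges are explained. This gives at least $w$ explained edges, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By Lemma~\ref{lem:gap} and \eqref{eq:alpha}, the given protocol answers correctly with probability at least $2/3-o(1)$ on each of the two distributions. We use it to solve the problem of Proposition~\ref{prp:disj}, with $n$ players and universe $[u]$.

Using shared coins, the players assign $M$ tokens independently and uniformly to the $n^3$ parties. They give up unless the first $n$ tokens go to distinct parties, and every party receives at least $u$ tokens. The first condition fails with probability at most $1/n$. Each party expects $2u$ tokens, so the Chernoff bound shows that the second fails with probability at most $n^3e^{-u/4}$. The players also draw, for each $i\in[u]$, an independent uniform $\mathbf J_i\in\cJ^L$ and an independent uniform permutation $\pi_i$ of $[n]$.

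Player $\ell$ simulates the party that received token $\ell$. It gives this party the edges
\[
e(\mathbf J_i,\pi_i(\ell))\qquad\text{for }i\in S_\ell.
\]
It then adds fresh noise edges until the party has as many edges as tokens. This is possible because $|S_\ell|\le u$. Every other party gets one noise edge per token, drawn from the shared coins, so any player can simulate it.

If the sets are pairwise disjoint, then each pair $(\mathbf J_i,\pi_i)$ is used at most once. All $M$ edges are then independent noise edges. If the sets have a common element $i^*$, then that element contributes the entire perfect matching of $\mathbf J_{i^*}$, assigned to the first $n$ tokens in uniformly random order. All the other edges are again independent noise edges.

In the two cases, the parties therefore hold a randomly partitioned No input and Yes input respectively, conditioned on an event of probability $1-o(1)$. Running the protocol solves the disjointness problem with error at most $1/3+o(1)$. By Proposition~\ref{prp:disj}, its cost is $\Omega(u/n)=\Omega(n^{c+3})$. A one-way protocol sends at most $n^3$ messages, so one of them has $\Omega(n^c)$ bits.
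\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Take an $r$-pass algorithm that uses $s$ bits of memory. In the $n^3$-party robust model, let each party shuffle its own edges uniformly. Concatenating the lists of the parties gives a uniformly random order of the input. The parties run the algorithm on this order, and each of them writes the memory state on the blackboard when its turn ends. This costs $O(rn^3s)$ bits. Theorem~\ref{thm:comm} gives $s=\Omega(n^c/r)$.
\end{proof}

\end{document}
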